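\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
{\theoremstyle{definition}\newtheorem{Remark}[Theorem]{Remark}}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\D{{\mathbb D}}
\def\d{{\mathrm d}}
\def\i{{\mathrm i}}
\def\pa{\partial}
\def\Om{\Omega}
\def\vp{\varphi}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\supp{\operatorname{supp}}
\def\dist{\operatorname{dist}}

\begin{document}

\title{Periods of the Schwarz Function and Finiteness Theorems\\ for Quadrature Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A quadrature identity does not determine a simply connected plane domain uniquely. We prove that it determines the domain up to finitely many possibilities: an identity of order $n$ holds on at most $(2n+1)^{10n+4}$ simply connected domains. A domain with $p$ holes is determined, up to a number of possibilities depending only on $n$, by the identity and $p$ real periods of its Schwarz function. In particular, a distribution with finite support has finitely many quadrature domains for harmonic functions. An arbitrary compactly supported distribution has at most countably many. The boundaries may be singular, and the data need not be generic.

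\medskip
\noindent{\it Key words:} quadrature domain; Schwarz function; variational formulas; o-minimal structures

\noindent{\it 2020 Mathematics Subject Classification:} 31A25; 30C20; 14P10; 03C64
\end{abstract}

\section{Introduction}

Quadrature domains are the exactly solvable cases of the inverse problem of the logarithmic potential and of Laplacian growth (see \cite{GS,VE} for surveys). Let $\mu$ be a compactly supported distribution in $\C$. A bounded domain $\Om\supset\supp\mu$ is a \emph{quadrature domain} for $\mu$ if
\begin{equation}\label{QI}
\int_\Om f\,\d A=\mu(f)
\end{equation}
for every integrable holomorphic function $f$ on $\Om$, where $\d A$ is the area measure. If $\mu$ is real and \eqref{QI} holds for all integrable harmonic $f$, then $\Om$ is a \emph{harmonic quadrature domain}. The classical case \cite{AS} is that of an identity of \emph{order} $n$:
\begin{equation}\label{point}
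\mu(f)=\sum_{j=1}^m\sum_{k=0}^{n_j-1}c_{jk}f^{(k)}(a_j),\qquad c_{j,n_j-1}\neq0,\qquad n_1+\dots+n_m=n,
\end{equation}
with distinct nodes $a_j$. When counting domains we identify those which differ by a set of zero area.

The inverse problem asks how far $\mu$ determines $\Om$. For simply connected domains the question goes back to Aharonov and Shapiro \cite{AS}; see also \cite{G90,Zal}. Uniqueness holds for domains star-shaped about a common point \cite{Nov} and for subharmonic quadrature domains \cite{Sak82}. In general it fails: Lazebnik and Lundberg \cite{LL} recently constructed two simply connected domains with the same one-point identity. Gustafsson \cite{G83} showed that domains with $p$ holes occur in $p$-parameter families with a fixed identity.

This leaves the finiteness problem. Can infinitely many simply connected domains, or infinitely many harmonic quadrature domains, share one identity \eqref{point}? Can a family with $p$ holes have more than $p$ parameters? Local uniqueness is known near domains with smooth boundary \cite{GS,VE}. However, quadrature domains can have cusps and double points, and at a cusp the Jacobian of the equations for the conformal map vanishes (see \cite{KT} for polynomial maps). These equations were analyzed for low orders by computer algebra in \cite{AHT}, where it is noted that their number of solutions is unknown in general.

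We now state the results. The first one concerns the simply connected case.

\begin{Theorem}\label{T1}
An identity of order $n$ has at most $(2n+1)^{10n+4}$ simply connected quadrature domains.
\end{Theorem}

Call a domain \emph{complete} if it is the interior of its closure. Every quadrature domain agrees with a complete one up to a set of zero area. To a complete quadrature domain of finite order with $p$ holes we attach in Section~\ref{S2} real periods $I_1\le\dots\le I_p$. They measure the difference between the potentials of $\Om$ and of $\mu$ in the holes.

\begin{Theorem}\label{T2}
For every $n$ there is $N(n)<\infty$ such that the following holds for every identity of order $n$.
\begin{enumerate}
\item[$(a)$] At most $N(n)$ complete quadrature domains have given $p$ and given periods $I_1,\dots,I_p$.
\item[$(b)$] The complete quadrature domains with $p$ holes are parametrized by finitely many cells of dimension at most $p$.
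\item[$(c)$] A real distribution which acts on holomorphic functions by \eqref{point} and is supported at the nodes has at most $N(n)$ harmonic quadrature domains.
\end{enumerate}
\end{Theorem}

The third result allows any compact support, so the boundaries need not be algebraic.

\begin{Theorem}\label{T3}
Let $\mu$ be a compactly supported distribution.
\begin{enumerate}
\item[$(a)$] For every connected open set $G\supset\supp\mu$, only finitely many simply connected quadrature domains for $\mu$ contain $G$. Hence there are at most countably many in all.
\item[$(b)$] If $\mu$ is real, it has at most countably many harmonic quadrature domains.
\end{enumerate}
\end{Theorem}

The proofs use the differential $S\,\d z$, where $S$ is the Schwarz function. When $\mu$ is fixed, the variation of this differential is holomorphic, so it vanishes once its periods do. This principle is standard in the theory of Whitham hierarchies \cite{Kr}, and it was applied to smooth multiply connected domains in \cite{KMZ}. We do not use it to invert a Jacobian. We apply it along paths in the solution set, which may be singular, and conclude that the domain is constant on each connected component (Sections~\ref{S3}--\ref{S5}). For Theorem~\ref{T2} one must also control degenerations of the topology and transcendental period conditions. This is done in Section~\ref{S6} by o-minimality.

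\section{The Schwarz function and its periods}\label{S2}

\subsection{The Schwarz function}

For a bounded open set $\Om$ put
\[
U_\Om(z)=\frac2\pi\int_\Om\log|z-\xi|\,\d A(\xi),\qquad
C_\Om(z)=\frac1\pi\int_\Om\frac{\d A(\xi)}{z-\xi},\qquad
R(z)=\frac1\pi\,\mu\Bigl(\frac1{z-\cdot}\Bigr).
\]
Then $U_\Om\in C^1(\C)$, $\pa U_\Om=C_\Om$ and $\bar\pa C_\Om=\mathbf 1_\Om$. The function $R$ is holomorphic off $\supp\mu$. If $\Om$ is a quadrature domain, then
\begin{equation}\label{CR}
C_\Om=R\quad\text{on }\C\setminus\Om .
\end{equation}
Conversely, \eqref{CR} implies \eqref{QI}, because the Cauchy kernels with poles outside $\Om$ span a dense subspace of the integrable holomorphic functions \cite{Bers}.

The function $h=\bar z-C_\Om$ is holomorphic in $\Om$ and continuous in $\C$. The \emph{Schwarz function}
\[
S=R+h
\]
is holomorphic in $\Om\setminus\supp\mu$ and equals $\bar z$ on $\pa\Om$.

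We need two known facts about the boundary.
\begin{enumerate}
\item[(B1)] By Sakai's regularity theorem \cite{Sak91}, each boundary point of a quadrature domain is a regular analytic point, a tangential double point, a cusp, or an interior point of $\overline\Om$ near which $\pa\Om$ lies in an analytic arc. Thus $\pa\Om$ has zero area. The interior of $\overline\Om$ is again a quadrature domain, harmonic if $\Om$ is. It has finitely many boundary components, and none of them is a point.
\item[(B2)] The boundary of a complete quadrature domain of order $n$ lies in the zero set of a nonzero real polynomial of degree at most $2n$ \cite{AS,G83}.
\end{enumerate}

Let $D_s$ be the unit disc $\D$ with $p$ disjoint closed discs removed. Here $s\in\R^{3p}$ lists their centres $e_\alpha$ and radii $r_\alpha$. The boundary circles are $\Gamma_0=\pa\D$ and $\Gamma_1,\dots,\Gamma_p$. By (B1) and Koebe's theorem, every complete quadrature domain is a conformal image of some $D_s$. The next lemma is classical \cite{AS,G83}.

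\begin{Lemma}\label{refl}
Let $\vp$ map $D_s$ conformally onto a quadrature domain $\Om$. Then $\vp$ and $g=h\circ\vp$ extend holomorphically across $\pa D_s$, and
\begin{equation}\label{RH}
\bar\vp=R\circ\vp+g\quad\text{on }\pa D_s .
\end{equation}
If $p=0$, then $S\circ\vp$ is the analytic continuation of $\vp^\#(\zeta)=\overline{\vp(1/\bar\zeta)}$ across the unit circle.
\end{Lemma}

\begin{proof}
The function $\psi=S\circ\vp$ is holomorphic in $D_s$ near the boundary, and $\psi-\bar\vp\to0$ at the boundary. Hence the imaginary parts of $\vp+\psi$ and $\i(\vp-\psi)$ tend to zero there. Both functions extend by the reflection principle, and $\psi=\bar\vp$ on $\pa D_s$. Finally, $g=\psi-R\circ\vp$ near $\pa D_s$.
\end{proof}

\subsection{Periods}

For the functional \eqref{point} define, with the principal branch of the logarithm,
\begin{equation}\label{V}
V(z)=\frac2\pi\re\sum_{j=1}^m\Bigl(c_{j0}\operatorname{Log}(z-a_j)-\sum_{k\ge1}\frac{(k-1)!\,c_{jk}}{(z-a_j)^k}\Bigr).
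\end{equation}
Every continuous branch of $V$ satisfies $\pa V=R$. Two branches differ by an element of the countable group $\Lambda=\sum_j4(\im c_{j0})\Z$.

Let $\Om$ be a complete quadrature domain and put $u=U_\Om-V$. By (B2), $\Om$ is semialgebraic. Its complement has an unbounded component $H_0$ and holes $H_1,\dots,H_p$. Any two points of one component are joined in it by a piecewise smooth path. By \eqref{CR}, a continuous branch of $u$ is constant along such a path. Hence $u(H_\alpha)$ lies in one coset of $\Lambda$. Moreover, $u(H_\alpha)$ is finite: the cuts of the logarithms divide $H_\alpha$ into finitely many connected semialgebraic pieces, and $u$ is constant on each. Set
\[
I_\alpha=\min_{H_\alpha}u,\qquad\alpha=1,\dots,p,
\]
and number the holes so that $I_1\le\dots\le I_p$. Since $\sum_jc_{j0}$ is the area of $\Om$, the function $u$ tends to zero along the positive real axis. Therefore
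\begin{equation}\label{values}
u(\C\setminus\Om)\subset\{0,I_1,\dots,I_p\}+\Lambda .
\end{equation}

Inside $\Om$ we have $\d u=2\re\bigl((\bar z-S)\,\d z\bigr)$. So, modulo $\Lambda$, the number $I_\alpha$ is the integral of this form from $H_0$ to $H_\alpha$. If all $c_{j0}$ are real, then $\Lambda=0$.

For a real distribution $\mu$ with arbitrary compact support we put $V=\frac2\pi\,\mu*\log|\cdot|$. This agrees with \eqref{V} when the support is finite. Applying \eqref{QI} to logarithmic kernels gives
\begin{equation}\label{harm}
U_\Om=V\quad\text{on }\C\setminus\Om
\end{equation}
for every harmonic quadrature domain. In particular, all its periods vanish.

\section{Variational formulas}\label{S3}

For a smooth $1$-form $\beta$ on $\C$ with $\d\beta=b\,\d A$, and a map $\vp$ which is $C^1$ on $\overline{D_s}$, put
\[
J_\beta(s,\vp)=\int_{\pa D_s}\vp^*\beta .
\]
If $\vp$ maps $D_s$ conformally onto $\Om$, then $J_\beta=\int_\Om b\,\d A$. So the numbers $J_\beta$ determine $\Om$ up to a set of zero area. They are also defined for maps which are not univalent, and we shall use paths passing through such maps.

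Consider a $C^1$ family $(s_t,\vp_t)$. A dot denotes the derivative in $t$ at fixed $\zeta$. On the surface $\{(t,\zeta):\zeta\in\pa D_{s_t}\}$ put $\Phi(t,\zeta)=\vp_t(\zeta)$. Define a $1$-form $\omega$ on $\pa D_{s_t}$ by
\begin{equation}\label{om}
\d\bar\Phi\wedge\d\Phi=\d t\wedge\omega .
\end{equation}
Since $\d\bar z\wedge\d z=2\i\,\d A$, the form $\omega$ is purely imaginary. Stokes' theorem gives
\begin{equation}\label{Jdot}
\frac{\d}{\d t}J_\beta=\frac1{2\i}\int_{\pa D_{s_t}}(b\circ\vp_t)\,\omega .
\end{equation}
Let $\zeta_0=1$ and $\zeta_\alpha=e_\alpha+r_\alpha$ be marked points on the boundary circles.

\begin{Lemma}\label{van}
Suppose that, for some $t$, the form $\omega$ extends to a holomorphic differential in $D_{s_t}$, continuous up to the boundary, and that $\re\int_{\zeta_0}^{\zeta_\alpha}\omega=0$ for $\alpha=1,\dots,p$. Then $\omega=0$, and $\frac{\d}{\d t}J_\beta=0$ at $t$ for all $\beta$.
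\end{Lemma}

\begin{proof}
The closed form $\re\omega$ vanishes along every boundary circle. Hence $\re\omega=\d H$ for a single-valued harmonic function $H$ which is constant on each circle. By assumption these constants coincide. So $H$ is constant and $\omega=0$. Now apply \eqref{Jdot}.
\end{proof}

\begin{Proposition}\label{var}
Let $(s_t,\vp_t,g_t)$ be a $C^1$ family of solutions of \eqref{RH} with fixed $\mu$. Assume that $\vp_t$, $g_t$ are holomorphic and $C^2$ up to the boundary, that $\dot\vp$, $\dot g$ are $C^1$ up to the boundary, and that $\vp_t(\pa D_{s_t})$ does not meet $\supp\mu$. Then $\omega$ is the boundary value of the holomorphic differential
\begin{equation}\label{omg}
\omega=\dot g\,\d\vp-\dot\vp\,\d g .
\end{equation}
If $\mu$ is real and
\begin{equation}\label{P}
P_\alpha=\bigl[\,|\vp|^2-V\circ\vp\,\bigr]_{\zeta_0}^{\zeta_\alpha}-2\re\int_{\zeta_0}^{\zeta_\alpha}g\,\d\vp ,
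\end{equation}
with paths of integration varying continuously, then
\begin{equation}\label{Pdot}
\frac{\d P_\alpha}{\d t}=-2\re\int_{\zeta_0}^{\zeta_\alpha}\omega .
\end{equation}
\end{Proposition}

\begin{proof}
We have $\d(R\circ\Phi)\wedge\d\Phi=0$. So by \eqref{RH} the left-hand side of \eqref{om} equals
\[
(\dot g\,\d t+g'\d\zeta)\wedge(\dot\vp\,\d t+\vp'\d\zeta)=\d t\wedge(\dot g\,\d\vp-\dot\vp\,\d g).
\]
This proves \eqref{omg}.

Write $w=\dot\vp+\vp'\dot\zeta$ for the velocity of the image of a marked point. By \eqref{RH} and $\pa V=R$, the derivative of the bracket in \eqref{P} is $2\re[gw]_{\zeta_0}^{\zeta_\alpha}$. Integration by parts gives
\[
\frac{\d}{\d t}\int_{\zeta_0}^{\zeta_\alpha}g\,\d\vp=\int_{\zeta_0}^{\zeta_\alpha}\omega+[gw]_{\zeta_0}^{\zeta_\alpha},
\]
and \eqref{Pdot} follows.
\end{proof}

Formula \eqref{omg} involves no division by $\vp'$. This is why cusps cause no difficulty.

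If $(s,\vp,g)$ comes from a domain $\Om$ as in Lemma~\ref{refl}, then $\d U_\Om=\d|z|^2-2\re(h\,\d z)$ in $\Om$. Hence $P_\alpha$ is the increment of $U_\Om-V$ from $\vp(\zeta_0)$ to $\vp(\zeta_\alpha)$. By \eqref{harm}, it vanishes for a harmonic quadrature domain, whatever the path.

\section{Simply connected domains of finite order}\label{S4}

Here we prove Theorem~\ref{T1}. For the functional \eqref{point} we have
\[
R=\sum_{j=1}^mR_j,\qquad R_j(z)=\frac{q_j(z)}{(z-a_j)^{n_j}},\qquad\deg q_j<n_j,\qquad q_j(a_j)\ne0 .
\]
Take as unknowns a complex polynomial $Q$ of degree at most $n$, points $\lambda_1,\dots,\lambda_m\in\C$, and numbers $y_1,\dots,y_m\in\R$. Put
\[
B(\zeta)=\prod_j(1-\bar\lambda_j\zeta)^{n_j},\qquad
\tilde B(\zeta)=\prod_j(\zeta-\lambda_j)^{n_j},\qquad
\tilde Q(\zeta)=\zeta^n\,\overline{Q(1/\bar\zeta)} .
\]
Let $\vp=Q/B$, so that $\vp^\#=\tilde Q/\tilde B$. Consider the polynomials in $\zeta$
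\begin{equation}\label{Fj}
F_j=(Q-a_jB)^{n_j}\tilde Q-\tilde BB^{n_j}q_j(Q/B)
=\tilde BB^{n_j}\bigl((\vp-a_j)^{n_j}\vp^\#-q_j(\vp)\bigr).
\end{equation}
Let $Z$ be the real algebraic set defined by the following equations for $j=1,\dots,m$:
\begin{equation}\label{Z}
(1-|\lambda_j|^2)y_j^2=1,\qquad Q(\lambda_j)=a_jB(\lambda_j),\qquad F_j^{(k)}(\lambda_j)=0\quad(0\le k<2n_j).
\end{equation}

\begin{Lemma}\label{Zlem}
At every point of $Z$, the function $\vp$ is holomorphic on $\overline\D$, and $\vp^\#-R_j\circ\vp$ is holomorphic at $\lambda_j$. A Riemann map of any simply connected quadrature domain for $\mu$ arises from a point of~$Z$.
\end{Lemma}

\begin{proof}
The first equation in \eqref{Z} gives $|\lambda_j|<1$, so $B$ has no zeros in $\overline\D$. The second gives $\vp(\lambda_j)=a_j$, so the $\lambda_j$ are distinct. By \eqref{Fj}, the third says that
\begin{equation}\label{ord}
(\vp-a_j)^{n_j}\vp^\#-q_j(\vp)=O\bigl((\zeta-\lambda_j)^{n_j}\bigr).
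\end{equation}
The pole of $\vp^\#$ at $\lambda_j$ has order at most $n_j$, and $q_j(a_j)\neq0$. Hence the zero of $\vp-a_j$ at $\lambda_j$ is simple. Dividing \eqref{ord} by $(\vp-a_j)^{n_j}$ proves the first statement.

Now let $\vp$ be a Riemann map of a quadrature domain, and put $\lambda_j=\vp^{-1}(a_j)$. By Lemma~\ref{refl}, $\vp^\#$ extends to a rational function which equals $S\circ\vp$ in $\D$. It has poles of order $n_j$ at the $\lambda_j$ and no other poles on the sphere. So it has the form $\tilde Q/\tilde B$. Since $S-R_j$ is holomorphic at $a_j$, relation \eqref{ord} holds, and so does \eqref{Z} for suitable $y_j$.
\end{proof}

\begin{Proposition}\label{Zconst}
Each function $J_\beta$ is constant on the connected components of $Z$.
\end{Proposition}

\begin{proof}
Two points of a component are joined by a continuous semialgebraic path, which is $C^1$ except at finitely many points. Since $J_\beta$ is continuous, it suffices to consider a $C^1$ path.

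On the unit circle $\bar\vp=\vp^\#$, so $\omega$ is the restriction of the rational differential
\[
\dot\vp^\#\,\d\vp-\dot\vp\,\d\vp^\# .
\]
Its only possible poles in $\overline\D$ are the $\lambda_j$. Near $\lambda_j$ write $\vp^\#=R_j\circ\vp+g_j$. The function $g_j$ is holomorphic by Lemma~\ref{Zlem}. It is $C^1$ in $t$ by the Cauchy formula on a small fixed circle. The terms containing $R_j'$ cancel, and the differential equals $\dot g_j\,\d\vp-\dot\vp\,\d g_j$ near $\lambda_j$. So it is holomorphic on $\overline\D$, and Lemma~\ref{van} applies with $p=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
By Lemma~\ref{Zlem} and Proposition~\ref{Zconst}, the number of domains is at most the number of components of $Z$. By Milnor's theorem \cite{Mil}, a subset of $\R^M$ defined by polynomial equations of degree at most $k$ has at most $k(2k-1)^{M-1}$ components.

In our case $M=2(n+1)+3m\le5n+2$. Each of $Q$, $\tilde Q$, $B$, $\tilde B$ has total degree at most $2n$ in $\zeta$ and the unknowns. So we may take $k=2n(n+1)$. Since $2k<(2n+1)^2$, there are at most $(2n+1)^{10n+4}$ components.
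\end{proof}

\section{Distributions with arbitrary compact support}\label{S5}

We now replace $Z$ by the zero set of an analytic Fredholm map.

Let $\mathcal W$ be the Banach algebra of functions $\sum_{k\in\Z}f_k\eta^k$ on the unit circle with norm $\sum(1+|k|)^2|f_k|$. Let $\mathcal W_+$ be the subalgebra with $f_k=0$ for $k<0$. Put $m_0(\zeta)=\zeta$ and $m_\alpha(\zeta)=r_\alpha/(\zeta-e_\alpha)$ for $\alpha\ge1$. We use $\eta=m_\alpha(\zeta)$ as a coordinate on $\Gamma_\alpha$. Consider holomorphic functions on $D_s$ of the form
\[
\vp=\sum_{\alpha=0}^p\vp_\alpha\circ m_\alpha,\qquad g=\sum_{\alpha=0}^pg_\alpha\circ m_\alpha,
\]
where $\vp_\alpha,g_\alpha\in\mathcal W_+$, and $\vp_\alpha(0)=g_\alpha(0)=0$ for $\alpha\geq1$. Every function holomorphic on $\overline{D_s}$ has a unique representation of this form.

The triples $(s,\vp,g)$ with $\vp(\pa D_s)\cap\supp\mu=\varnothing$ form an open subset $\mathcal U_p$ of a separable real Banach space. Equation \eqref{RH} says that the map
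\[
\mathcal F\colon\ \mathcal U_p\to\mathcal W^{p+1},\qquad
\mathcal F(s,\vp,g)=\bigl((\bar\vp-R\circ\vp-g)|_{\Gamma_\alpha}\bigr)_{\alpha=0}^p,
\]
vanishes.

\begin{Lemma}\label{Fred}
The map $\mathcal F$ is real analytic, and its derivative is Fredholm at every point.
\end{Lemma}

\begin{proof}
On $\Gamma_\alpha$ we have $\vp=\vp_\alpha+\sum_{\gamma\ne\alpha}\vp_\gamma\circ m_\gamma\circ m_\alpha^{-1}$, and similarly for $g$. For $\gamma\ne\alpha$ the map $m_\gamma\circ m_\alpha^{-1}$ sends a neighbourhood of the unit circle into a compact subset of $\D$. So composition with it is a compact operator $\mathcal W_+\to\mathcal W$, which depends analytically on $s$. Composition with $R$ is analytic by the holomorphic functional calculus in $\mathcal W$. Hence $\mathcal F$ is analytic.

Up to compact operators and finite-dimensional summands, the derivative is a direct sum of operators
\[
\mathcal W_+\oplus\mathcal W_+\to\mathcal W,\qquad(f_1,f_2)\mapsto\bar f_1-\rho f_1-f_2,\qquad\rho=R'\circ\vp|_{\Gamma_\alpha}\in\mathcal W .
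\]
The term $f_2$ accounts for the nonnegative Fourier modes. It remains to consider $f_1\mapsto\Pi_-\bar f_1-\Pi_-(\rho f_1)$, where $\Pi_-$ is the projection onto the negative modes. The first term is onto $\Pi_-\mathcal W$, and its kernel consists of the constants. The second term has finite rank when $\rho$ is a trigonometric polynomial, so it is compact for every $\rho\in\mathcal W$.
\end{proof}

\begin{Proposition}\label{loc}
Assume that $p=0$ or that $\mu$ is real. Let $x\in\mathcal U_p$ be a solution of
\begin{equation}\label{sys}
\mathcal F=0,\qquad P_1=\dots=P_p=0 .
\end{equation}
Then $x$ has a neighbourhood in which every solution $x'$ of \eqref{sys} satisfies $J_\beta(x')=J_\beta(x)$ for all~$\beta$.
\end{Proposition}

\begin{proof}
The functions $P_\alpha$ are real analytic near $x$. To see this, take the ends of each path of integration to be fixed radial segments in the coordinates $m_0$ and $m_\alpha$. The rest of the path stays in a compact subset of $D_s$.

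By Lemma~\ref{Fred}, the system \eqref{sys} is given by an analytic Fredholm map. By the Lyapunov--Schmidt reduction, its solutions near $x$ form an analytic subset of a finite-dimensional analytic submanifold of $\mathcal U_p$. By \L ojasiewicz's triangulation theorem \cite{Loj}, every solution close enough to $x$ is joined to $x$ by a continuous path of solutions which is analytic except at finitely many points.

Along such a path, Proposition~\ref{var} verifies the hypotheses of Lemma~\ref{van}. So each $J_\beta$ is constant along it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
$(b)$ By (B1), Lemma~\ref{refl} and the last paragraph of Section~\ref{S3}, every complete harmonic quadrature domain gives a solution of \eqref{sys} in some $\mathcal U_p$. By Proposition~\ref{loc}, the domain is a locally constant function on the set of these solutions. A locally constant function on a subset of a separable metric space takes at most countably many values.

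$(a)$ We may assume that $G$ is bounded. Fix $z_0\in G$ and a compact neighbourhood $K\subset G$ of $\supp\mu$. For a simply connected quadrature domain $\Om\supset G$, let $\vp\colon\D\to\Om$ be a Riemann map with $\vp(0)=z_0$. The Schwarz--Pick lemma for $\vp^{-1}\colon G\to\D$ gives $r<1$, independent of $\Om$, such that $\vp^{-1}(K)\subset\{|\zeta|<r\}$. On the circle $|\zeta|=r$ we have
\[
S\circ\vp=\bar\vp-C_\Om\circ\vp+R\circ\vp .
\]
All three terms are bounded independently of $\Om$. Indeed, the Dirichlet integral of $\vp$ equals the area $\mu(1)$, we have $|C_\Om|\le2\sqrt{\mu(1)/\pi}$, and $R$ is bounded outside $K$. By Lemma~\ref{refl}, the maps $\vp$ are therefore holomorphic and uniformly bounded on $\{|\zeta|\le1/r\}$. So they form a relatively compact subset of $\mathcal W_+$.

Suppose that there are infinitely many domains. Then the Riemann maps $\vp_k$ of a sequence of distinct domains converge in $\mathcal W_+$. The curves $\vp_k(\pa\D)$ avoid $G$, and so does the limit curve. Hence the functions $g_k=\bar\vp_k-R\circ\vp_k$ also converge, and the limit is a zero of $\mathcal F$ in $\mathcal U_0$. By Proposition~\ref{loc}, the domains coincide for large $k$, a contradiction.

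Finally, every domain containing $\supp\mu$ contains a connected finite union of rational discs which covers $\supp\mu$. There are countably many such unions.
\end{proof}

\section{Finiteness of the period map}\label{S6}

In this section \emph{definable} means definable in the o-minimal structure $\R_{\rm an,exp}$ \cite{DM}. We use the standard properties of o-minimal structures \cite{vdD}: cell decomposition, monotonicity, definable choice, and the uniform bound on the size of the finite fibres of a definable map. In particular, a definable subset of $\R$ which is countable or has measure zero is finite.

We also use the following case of the theorem of Cluckers and Miller \cite{CM}. Let $f(x,\xi)$ be a finite sum of products of semialgebraic functions and logarithms of positive semialgebraic functions. If $f$ is integrable in $\xi$ for every $x$, then $\int f(x,\xi)\,\d\xi$ is a definable function of $x$. Consequently, for a semialgebraic family of bounded sets $\Om_x$, the functions $U_{\Om_x}(z)$ and $C_{\Om_x}(z)$ are definable in $(x,z)$. The function \eqref{V} is definable in $z$, $a_j$ and $c_{jk}$.

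\subsection{Definable one-parameter families}

We write $d_H$ for the Hausdorff distance.

\begin{Lemma}\label{Haus}
Let $K_t$ be a definable family of nonempty compact subsets of a fixed disc, with $t$ in an open interval. For all but finitely many $t$ we have $d_H(K_t,K_{t+r})=O(|r|)$ as $r\to0$.
\end{Lemma}

\begin{proof}
Put $e(K,K')=\max_{z\in K}\dist(z,K')$. Choose $z_r(t)\in K_t$, definably in $(r,t)$, at which $e(K_t,K_{t+r})$ is attained. Since $z_r(t+r)\in K_{t+r}$, we have
\[
e(K_t,K_{t+r})\le|z_r(t+r)-z_r(t)| .
\]
The coordinates of $z_r$ are bounded, and the number of their intervals of monotonicity is bounded independently of $r$. So the total variation of $z_r$ is at most a constant $C$. For a compact subinterval $T$ and small $r$ this gives
\[
\int_Te(K_t,K_{t+r})\,\d t\le C|r| .
\]
Replacing $(t,r)$ by $(t+r,-r)$ gives the same bound for $e(K_{t+r},K_t)$.

The one-sided limits of $d_H(K_t,K_{t+r})/|r|$ at $r=0$ exist in $[0,\infty]$ by monotonicity. By Fatou's lemma they are finite for almost every $t$. The exceptional set is definable, and hence finite.
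\end{proof}

\begin{Proposition}\label{rigid}
Let $\Om_t$ be a one-parameter family of complete quadrature domains for a fixed functional \eqref{point}, all with the same $p$ and the same periods. Assume that $\Om_t$ and $U_t=U_{\Om_t}$ are definable families. Then $\Om_t$ is constant on some interval.
\end{Proposition}

\begin{proof}
Shrink the interval so that all $\overline{\Om_t}$ lie in the interior of one closed disc $E$, and all nodes are at distance at least $\delta>0$ from $\pa\Om_t$. Shrink it again so that Lemma~\ref{Haus} holds at every $t$ for both families $E\setminus\Om_t$ and $\overline{\Om_t}$.

Put $u_t=U_t-V$. The set $\bigcup_tu_t(\C\setminus\Om_t)$ is definable, and it is countable by \eqref{values}. So it is finite. Let $\Sigma$ be the finite set obtained by adding to its elements all sums $\sum_j4\varepsilon_j\im c_{j0}$ with $\varepsilon_j\in\{0,\pm1\}$.

Fix $t$ and put $W=U_{t+r}-U_t$. We claim that
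\begin{equation}\label{small}
\max_E|W|=o(|r|),\qquad r\to0 .
\end{equation}

First, the symmetric difference of $\Om_t$ and $\Om_{t+r}$ lies within distance $O(|r|)$ of $\pa\Om_t$. Its area therefore tends to zero, and $W\to0$ uniformly on $E$.

Next, let $z\in E\setminus(\Om_t\cap\Om_{t+r})$ and $\tau\in\{t,t+r\}$. There is a point $z'\in E\setminus\Om_\tau$ with $|z-z'|=O(|r|)$. By \eqref{CR}, the function $\pa u_\tau=C_{\Om_\tau}-R$ vanishes at $z'$. The Cauchy transforms of subsets of $E$ are uniformly equicontinuous, and $R$ is Lipschitz at distance at least $\delta/2$ from the nodes. Hence $\pa u_\tau=o(1)$ on the segment $[z',z]$, uniformly in $z$. So a continuous branch of $u_\tau$ changes by $o(|r|)$ along the segment. Allowing for the jumps of the principal logarithms, we obtain
\[
\dist(u_\tau(z),\Sigma)=o(|r|).
\]
Thus $W(z)=u_{t+r}(z)-u_t(z)$ is within $o(|r|)$ of the finite set $\Sigma-\Sigma$. Since $W\to0$ uniformly, it follows that $W=o(|r|)$ uniformly on $E\setminus(\Om_t\cap\Om_{t+r})$.

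Finally, $W$ is harmonic in $\Om_t\cap\Om_{t+r}$ and continuous on $E$. The maximum principle gives \eqref{small}.

So for every $z\in E$ the function $t\mapsto U_t(z)$ has zero derivative everywhere, and is constant. Taking the Laplacian shows that the domains $\Om_t$ agree up to sets of zero area. Since they are complete, they coincide.
\end{proof}

\subsection{Proof of Theorem~\ref{T2}}

There are finitely many choices of $m,n_1,\dots,n_m$, so we may fix them. By (B2), a complete quadrature domain of order $n$ is the interior of the closure of a union of components of $\{F\neq0\}$, where $F\ne0$ is a real polynomial of degree at most $2n$. By cell decomposition, all bounded domains of this form are the members of one semialgebraic family $\Om_x$. By definable choice we may assume that different values of $x$ give different domains. The components of $\C\setminus\Om_x$ also vary in semialgebraic families, by semialgebraic triviality.

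Let $\mathcal Q$ be the set of pairs $(\mu,x)$ such that $\Om_x$ contains the nodes of $\mu$ and satisfies \eqref{CR}. This set is definable, and so is the period map
\[
\mathcal P\colon\ (\mu,x)\mapsto(\mu,p,I_1,\dots,I_p)
\]
on $\mathcal Q$. An infinite fibre of $\mathcal P$ would contain an injective definable curve, which contradicts Proposition~\ref{rigid}. So all fibres are finite, and their sizes are bounded by a constant $N(n)$. This proves $(a)$.

For fixed $\mu$ and $p$, the corresponding part of $\mathcal Q$ has a definable map to $\R^p$ with finite fibres. Its dimension is therefore at most $p$, and cell decomposition gives $(b)$.

The number $p$ of holes is bounded in the semialgebraic family $\Om_x$. All periods of a harmonic quadrature domain vanish by \eqref{harm}. Summing the bound in $(a)$ over $p$, and enlarging $N(n)$, we obtain $(c)$. \qed

\begin{Remark}
We close by comparing these statements with the earlier results and noting their limits.

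By \cite{LL}, the bound in Theorem~\ref{T1} cannot be replaced by $1$. By \cite{G83}, the dimension $p$ in Theorem~\ref{T2}$(b)$ is attained. The local uniqueness theorems for smooth boundaries exclude a continuous family passing through a smooth harmonic quadrature domain. They do not exclude families in which every member has a cusp, or sequences which accumulate at a singular domain. For identities of finite order, Theorems~\ref{T1} and~\ref{T2} exclude both.

We do not claim that the bound in Theorem~\ref{T1} is sharp, and the proof of Theorem~\ref{T2} gives no explicit value of $N(n)$. In Theorem~\ref{T3}$(b)$ we prove countability only. The arguments do not settle the finiteness problem in $\R^d$ for $d\ge3$, where neither (B2) nor conformal maps are available.
\end{Remark}

\end{document}
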